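\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\lra}[1]{\langle #1\rangle}

\title{On Degenerate Blowup in Nonlinear Heat Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a remainder vanishing to infinite order, the asymptotics of every solution of the Sobolev subcritical nonlinear heat equation in a full space-time neighbourhood of every blowup point, in any dimension. The profile is given by a smooth submanifold and a smooth nonnegative function on it. Conversely, every such profile of finite type occurs.
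\end{abstract}

\section{Introduction}

This paper is about the shape of the singularities of the nonlinear heat equation
\begin{equation}\label{NLH}
\p_tu=\Delta u+|u|^{p-1}u,\qquad u(\cdot,0)=u_0\in L^\infty(\R^n),
\end{equation}
where $p>1$ and $n\ge1$. Suppose that the maximal existence time $t^*$ is finite. A point $a$ is a blowup point if $u$ is unbounded in every neighbourhood of $(a,t^*)$. Describing the blowup profile is one of the two basic problems listed by Egli, Gang, Kong and Sigal \cite{EGKS}, who treat it for an open set of initial data. In full generality it consists of two questions:
\begin{enumerate}
\item What does an arbitrary solution look like near an arbitrary blowup point?
\item Which of these behaviours actually occur?
\end{enumerate}
We answer the first up to a remainder which vanishes to infinite order at the point, and the second for all profiles which dominate this remainder.

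Call $a$ an \emph{ODE point} if
\begin{equation}\label{ODE}
|u|\to\infty\quad\text{and}\quad \Delta u=o(|u|^p)\qquad\text{as }(x,t)\to(a,t^*).
\end{equation}
If $(n-2)p<n+2$, then every blowup point of every solution of \eqref{NLH} is an ODE point; this is recalled at the end of the introduction. We write $A\lesssim B$ for $A\le CB$, $A\asymp B$ for $A\lesssim B\lesssim A$, $A\sim B$ for $A/B\to1$, and $\lra y=(1+|y|^2)^{1/2}$.

A \emph{profile datum} consists of an integer $0\le l\le n$, orthogonal coordinates $x=(x',z)\in\R^l\times\R^{n-l}$, and $C^\infty$ functions $f(z)\in\R$ and $g(z)\in\R^l$, defined near $z=0$, with
\[
f\ge0,\qquad f=O(|z|^4),\qquad g=O(|z|^2).
\]
The datum is of \emph{finite type} if $f\gtrsim|z|^K$ near $0$ for some $K$. Its profile is
\begin{equation}\label{Gamma}
\Gamma_{f,g}(x,t):=\Gamma\big(x'-g(z),\,t^*-t+f(z)\big),\qquad
\Gamma(\xi,\theta):=\theta+\frac{p-1}{4p}\,\frac{|\xi|^2}{|\ln(\theta+|\xi|^2)|}.
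\end{equation}

\begin{thm}\label{main1}
Let $p>1$, and let the origin be an ODE point of a solution $u$. (For $(n-2)p<n+2$, it may be any blowup point.) Then there is a profile datum such that, for every $M$,
\begin{equation}\label{asym}
\frac{|u(x,t)|^{1-p}}{p-1}=\Gamma_{f,g}(x,t)+o\big(\Gamma_{f,g}(x,t)+|x|^M\big)\qquad\text{as }(x,t)\to(0,t^*).
\end{equation}
\end{thm}

\begin{thm}\label{main2}
Let $p>1$. Let $a_1,\dots,a_J$ be distinct points of $\R^n$, and for each of them choose any profile datum of finite type.
\begin{enumerate}
\item[(1)] There is a nonnegative $u_0\in C_c^\infty(\R^n)$ whose solution blows up at a finite time $t^*$, exactly at $a_1,\dots,a_J$, with
\begin{equation}\label{exact}
u(a_i+x,t)\sim\big[(p-1)\,\Gamma_{f_i,g_i}(x,t)\big]^{-\frac1{p-1}}\qquad\text{as }(x,t)\to(0,t^*).
\end{equation}
\item[(2)] There is a finite dimensional space $\mathcal F\subset C_c^\infty(\R^n)$ such that, for every $h$ of small $C^2$ norm, some initial condition in $u_0+h+\mathcal F$ gives the same blowup time, blowup points and asymptotics.
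\end{enumerate}
\end{thm}

\begin{cor}\label{iff}
Let $(n-2)p<n+2$. If $0$ is a blowup point and $|u|\lesssim|x|^{-K}$ near $(0,t^*)$ for some $K$, then $|u|\sim[(p-1)\Gamma_{f,g}]^{-1/(p-1)}$ for a datum of finite type. Every datum of finite type arises in this way.
\end{cor}

\noindent\textbf{Remarks.} 1) According to \eqref{asym}, the solution concentrates along the submanifold $x'=g(z)$ and has the stable $l$-dimensional profile across it. The slice through $z$ behaves as if it were to blow up at time $t^*+f(z)$. For $l=n$ this is the profile of \cite{BK,MZ1,EGKS}. For $l=0$ the profile is simply $t^*-t+f(x)$.

2) Letting $t\to t^*$ in \eqref{asym} gives the final profile $u(\cdot,t^*)$. It also shows that blowup points $x$ near $0$ satisfy
\begin{equation}\label{set}
|x'-g(z)|+f(z)=O(|x|^M)\qquad\text{for every }M.
\end{equation}

3) Theorem \ref{main1} is local. Its proof uses only \eqref{ODE} and the equation near $(0,t^*)$.

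4) We do not decide whether every isolated blowup point is of finite type, nor which data of infinite type occur. In particular, we do not settle whether a solution can blow up on an ellipse. Theorem \ref{main2}, applied to $f+|z|^{2M}$, shows that there is no obstruction at any finite order.

\medskip
We now review the earlier results closest to ours. Put $\tau=t^*-t$ and $\kappa=(p-1)^{-1/(p-1)}$. In the subcritical range, Giga and Kohn \cite{GK} proved that $\tau^{1/(p-1)}u(y\sqrt\tau,t)\to\pm\kappa$ if $0$ is a blowup point (see also \cite{GMS}). The next term was found in \cite{FK,FL,HV,V1,V2}. For a positive solution which is not constant in space, one of the following holds locally uniformly in $\xi$:
\begin{align}
\tau^{\frac1{p-1}}u\big(\xi\sqrt{\tau|\ln\tau|},t\big)&\to\kappa\Big(1+\tfrac{p-1}{4p}(\xi_1^2+\dots+\xi_l^2)\Big)^{-\frac1{p-1}},\label{Va}\\
\tau^{\frac1{p-1}}u\big(\xi\tau^{1/m},t\big)&\to\kappa\big(1+P(\xi)\big)^{-\frac1{p-1}}.\label{Vb}
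\end{align}
Here $1\le l\le n$, the coordinates are suitably rotated, and $P\not\equiv0$ is a nonnegative homogeneous polynomial of degree $m\ge4$. This determines the singularity if $l=n$ or if $P$ is positive definite. In the other, degenerate, cases it does not determine the behaviour along the null directions.

When the blowup set is assumed to be a manifold, the behaviour near it was studied by Zaag \cite{Z1,Z2} and by Ghoul, Nguyen and Zaag \cite{GNZ}. In the case \eqref{Vb}, Merle and Zaag \cite{MZ4} gave expansions to all orders for bounded $y$. For $n=2$ they deduced that a sequence of blowup points tending to $0$ satisfies, up to symmetries and a subsequence, either $x_1=o(x_2^2)$ or $x_1\sim cx_2^\beta|\ln x_2|^\alpha$. Our estimate \eqref{set} shows that $\alpha$ is always zero. Indeed, the Taylor series of $f$ begins with $P\not\equiv0$, and for $\alpha\ne0$ its monomials would have distinct orders of magnitude along the sequence.

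As for existence, the case $l=n$ of \eqref{Va} and all one-dimensional profiles were constructed in \cite{BK,MZ1}, and solutions with prescribed blowup points in \cite{Me}. Answering a question of Matano, Merle and Zaag \cite{MZ5} constructed the first isolated degenerate blowup point in the subcritical range. In our notation it has $n=2$, $l=0$ and $f$ proportional to $x_1^2x_2^2+\delta(x_1^6+x_2^6)$, with $\delta$ large. They also list extensions to positive definite $P$ and to several degenerate families. A supercritical example of a different nature is in \cite{MRS}. Theorem \ref{main2} shows that \emph{every} profile in \eqref{Va}--\eqref{Vb} occurs with a single blowup point: take $f=|z|^4$ in the first case, and $l=0$, $f=P+|x|^{m+2}$ in the second. To our knowledge, no isolated blowup point satisfying \eqref{Va} with $l<n$ was known.

Several ideas below come from these works. The weighted $L^\infty$ propagator estimates go back to \cite{BK} and are central in \cite{EGKS}. The matrix Riccati equation of Section \ref{sec:LS} is that of \cite{FK,FL,V2}. Comparison with a lower dimensional solution, in order to get beyond logarithmic errors, is due to \cite{Z1}, building on \cite{FZ}. Obtaining sign conditions by moving the centre of the blowup variables is from \cite{MZ4}. Expansions around a prescribed blowup surface were used for wave equations in \cite{KL,CMZ}.

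The argument has the following steps.
\begin{itemize}
\item Almost solutions (Section \ref{sec:BV}). Starting from an $l$-dimensional profile, we construct approximate solutions in the variables $x'-g(z)$, $t-f(z)$, $z$ and $\n f(z)$. The main point is to treat $\n f$ as an independent variable. Then every singular factor comes with enough powers of $\n f$, and the inequality $|\n f|^2\lesssim|z|f$ makes the expansion uniform along the null directions.
\item Reparametrization (Section \ref{sec:Rep}). We show that a given solution agrees to any order with an almost solution in a region slightly larger than $|x|\lesssim\sqrt\tau$. The unstable modes of the linearized equation determine the Taylor coefficients of $f$ and $g$.
\item Propagator estimates and effective equations (Sections \ref{sec:Prop} and \ref{sec:LS}). These provide the linear theory and identify the $l$-dimensional profile.
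\item Estimates of the fluctuation (Sections \ref{sec:Comp} and \ref{sec:Glue}). A barrier extends the approximation to the rest of the neighbourhood and forces $f\ge0$. In the opposite direction, a contraction argument turns almost solutions into solutions.
\end{itemize}
The estimates are formulated in Section \ref{sec:AP}, and the theorems are derived from them in Section \ref{sec:Main}.

Apart from standard parabolic theory, we use two known results.

(A) Let $(n-2)p<n+2$. Then $|u(a,t)|\to\infty$ at each blowup point $a$ \cite{GK,GMS}. Moreover, for every $\eps>0$ one has $|\Delta u|\le\eps|u|^p+C_\eps$ on $\R^n\times[t^*/2,t^*)$ (\cite{MZ2,MZ3}, together with the blowup rate of \cite{GMS}). Hence $|u(x,\cdot)|$ increases once it is large, and \eqref{ODE} follows.

(B) For every $p>1$ and in every dimension, \eqref{NLH} has a solution such that
\begin{equation}\label{stable}
\sup_x\Big|\tau^{\frac1{p-1}}u(x,t)-\kappa\Big(1+\frac{p-1}{4p}\frac{|x|^2}{\tau|\ln\tau|}\Big)^{-\frac1{p-1}}\Big|\to0\qquad\text{as }\tau\to0
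\end{equation}
(\cite{BK,MZ1}; see also \cite[Theorem 1.1]{DGZ}).

\section{Blowup Variables and Almost Solutions}\label{sec:BV}

From now on we shift time so that $t^*=0$, and we put
\[
\tau=-t,\qquad \rho=(|x|^2+\tau)^{1/2},\qquad y=x/\sqrt\tau,\qquad s=-\ln\tau,\qquad q=\frac p{p-1}.
\]
By $\p^\mu$ we denote a space-time derivative, and by $|\mu|$ its order, with $\p_t$ counted twice.

If $\phi>0$ and $u=((p-1)\phi)^{-1/(p-1)}$, then
\begin{equation}\label{Q}
\p_tu-\Delta u-u^p=-u^p\,\frac{Q(\phi)}{\phi},\qquad Q(\phi):=\phi\,(\p_t\phi-\Delta\phi+1)+q|\n\phi|^2 .
\end{equation}
Moreover,
\begin{gather}
Q(\phi+v)=\Big(1+\frac v\phi\Big)Q(\phi)+\phi L_\phi v+v(\p_tv-\Delta v)+q|\n v|^2,\label{Qexp}\\
L_\phi:=\p_t-\Delta+2q\frac{\n\phi}{\phi}\cdot\n-q\frac{|\n\phi|^2}{\phi^2}.\nonumber
\end{gather}
Near an ODE point we may assume $u>0$. Then $\phi=u^{1-p}/(p-1)$ solves $Q(\phi)=0$, and its first derivatives lie in the kernel of $L_\phi$. The following lemma is proved in the Appendix.

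\begin{lemma}\label{basic}
Let the origin be an ODE point. Then $\phi(0,t)\sim\tau$ and, as $\rho\to0$,
\[
\p_t\phi\to-1,\qquad (1-o(1))\tau\le\phi\lesssim\rho^2,\qquad \sqrt\tau\,|\n\phi|/\phi\to0,\qquad|\p^\mu\phi|\lesssim\tau^{-|\mu|/2}\phi .
\]
\end{lemma}

\paragraph{Two scales of functions.} For small $\delta>0$ let $R_\delta=\{0<\tau<\delta,\ |y|<\tau^{-\delta}\}$. For $k\in\Z$, the class $\cP^k$ consists of the functions $v$, smooth on some $R_\delta$, such that for each $\mu$ and each $\eps>0$ there is $\delta>0$ with
\begin{equation}\label{class}
|\p^\mu v|\lesssim\rho^{k-|\mu|-\eps}\quad\text{on }R_\delta .
\end{equation}
Functions which agree on some $R_\delta$ are identified. Replacing $\rho$ by $\sqrt\tau$ in \eqref{class} gives the same class. The class $\cS^k$ is defined by \eqref{class} with the full neighbourhoods $\{\tau>0,\ \rho<\delta\}$ in place of $R_\delta$.

We use these classes in all space dimensions, including zero, and write $\cK$ for either $\cP$ or $\cS$. Clearly $\cK^j\cK^k\subset\cK^{j+k}$ and $\p^\mu\cK^k\subset\cK^{k-|\mu|}$. By Lemma \ref{basic}, $\phi\in\cP^2$ and $1/\phi\in\cP^{-2}$.

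\paragraph{Almost solutions.} A \emph{base profile} is a positive function $\psi(\xi,t)$, $\xi\in\R^l$, with
\begin{equation}\label{base}
\psi\in\cK^2,\qquad1/\psi\in\cK^{-2},\qquad Q(\psi)\in\cK^3,\qquad\sqrt\tau\,|\n\psi|/\psi\to0\ \text{ as }(\xi,t)\to0.
\end{equation}
For $w\in\Z$ and $k\in\frac12\Z$, let $\cA^{w,k}$ be the space of finite sums of terms
\begin{equation}\label{mono}
z^\alpha\pi^\beta W(\xi,t),\qquad W\in\cK^j,\qquad j+|\beta|\ge w,\qquad j+|\alpha|+\tfrac32|\beta|\ge k,
\end{equation}
where $z,\pi\in\R^{n-l}$. Both indices add under multiplication.

Let $f=O(|z|^3)$ and $g=O(|z|^2)$ be polynomials; no sign is imposed on $f$. For a function $\Phi(\xi,t,z,\pi)$ put
\[
\Phi^{f,g}(x,t):=\Phi\big(x'-g(z),\,t-f(z),\,z,\,\n f(z)\big).
\]
Then $\p_{z_i}\Phi^{f,g}=(D_i\Phi)^{f,g}$ and $Q(\Phi^{f,g})=(Q_{f,g}(\Phi))^{f,g}$, where
\begin{gather*}
D_i:=\p_{z_i}-\pi_i\p_t-\p_ig\cdot\n_\xi+\sum\nolimits_j\p_i\p_jf\,\p_{\pi_j},\\
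Q_{f,g}(\Phi):=\Phi\Big(\p_t\Phi-\Delta_\xi\Phi-\sum D_i^2\Phi+1\Big)+q|\n_\xi\Phi|^2+q\sum(D_i\Phi)^2 .
\end{gather*}
Directly from \eqref{mono},
\begin{equation}\label{Dmap}
\p_{z_i}:\cA^{w,k}\to\cA^{w,k-1},\qquad D_i-\p_{z_i}:\cA^{w,k}\to\cA^{w-1,k-\frac12}.
\end{equation}
We call $\Phi\in\psi+\cA^{2,3}$ an \emph{almost solution of order $k$} for $(f,g)$ if $Q_{f,g}(\Phi)\in\cA^{2,k}$. Put
\[
L_0:=L_\psi-\Delta_z,
\]
where $L_\psi$ acts in the variables $(\xi,t)$.

\begin{lemma}\label{alg}
Let $\Phi\in\psi+\cA^{2,3}$ and $k\ge3$.
\begin{enumerate}
\item[(1)] $D_i\Phi\in\cA^{1,3/2}$, $D_i^2\Phi\in\cA^{0,1}$, and $\psi$ is an almost solution of order $3$.
\item[(2)] If $V\in\cA^{2,k}$, then $Q_{f,g}(\Phi+V)-Q_{f,g}(\Phi)-\psi L_0V\in\cA^{2,k+1/2}$.
\item[(3)] If $k$ is an integer, and $\tilde f-f$ and $\tilde g-g$ are homogeneous of degrees $k$ and $k-1$, then $Q_{\tilde f,\tilde g}(\Phi)-Q_{f,g}(\Phi)\in\cA^{2,k}$.
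\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $D_i\psi=-\pi_i\p_t\psi-\p_ig\cdot\n\psi\in\cA^{1,3/2}$ and
\[
D_i^2\psi=-\p_i^2f\,\p_t\psi-\p_i^2g\cdot\n\psi+(\pi_i\p_t+\p_ig\cdot\n_\xi)^2\psi\in\cA^{0,1}.
\]
Now use \eqref{Dmap} and \eqref{base}.

(2) The terms quadratic in $V$ lie in $\cA^{2,2k-2}\subset\cA^{2,k+1}$. By (1) and \eqref{Dmap}, the linear terms are equal modulo $\cA^{2,k+1/2}$ to
\[
\psi(\p_t-\Delta_\xi-\Delta_z)V+V(\p_t\psi-\Delta\psi+1)+2q\n\psi\cdot\n_\xi V=\psi L_0V+VQ(\psi)/\psi .
\]
The last term is in $\cA^{2,k+1}$.

(3) The operator $\tilde D_i-D_i$ maps $\cA^{w,m}$ into $\cA^{w-1,m+k-7/2}$, and it maps $\psi$, which is independent of $\pi$, into $\cA^{1,k-1}$. Hence $(\tilde D_i-D_i)\Phi\in\cA^{1,k-1}$. It follows that $(\tilde D_i\Phi)^2-(D_i\Phi)^2\in\cA^{2,k}$ and
\[
\tilde D_i^2\Phi-D_i^2\Phi=\tilde D_i(\tilde D_i-D_i)\Phi+(\tilde D_i-D_i)D_i\Phi\in\cA^{0,k-2}.\qedhere
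\]
\end{proof}

We shall estimate the functions $F^{f,g}$, $F\in\cA^{w,k}$, in two ways. First, on $R_\delta$ we have $|f|\ll\tau$ and $|g|\ll\sqrt\tau$. By the chain rule, the term \eqref{mono} therefore evaluates to an element of $\cP^{j+|\alpha|+2|\beta|}$. If $\beta=0$, this element is equal to $z^\alpha W(x',t)$ modulo $\cP^{j+|\alpha|+1}$. In particular,
\begin{equation}\label{eval}
F\in\cA^{w,k}\quad\Longrightarrow\quad F^{f,g}\in\cP^{\lceil k\rceil}.
\end{equation}

Second, suppose that $\tau+f(z)>0$, put $\ell^2=\tau+f(z)+|x'-g(z)|^2$, and assume that for some $r\le1$ and a fixed $C$,
\begin{equation}\label{regime}
|z|\lesssim r,\qquad r^C\lesssim\ell\lesssim r,\qquad|\n f(z)|^2\lesssim r\ell^2 .
\end{equation}
For the indices in \eqref{mono} we then have $|z^\alpha(\n f)^\beta|\,\ell^j\lesssim r^{|\alpha|+|\beta|/2}\ell^{j+|\beta|}\lesssim r^{k-w}\ell^w$. Thus, for every $\eps>0$,
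\begin{equation}\label{size}
F\in\cA^{w,k}\quad\Longrightarrow\quad|F^{f,g}|\lesssim r^{k-w-\eps}\ell^w,
\end{equation}
provided $(x'-g(z),t-f(z))$ lies in the region where the coefficients of $F$ obey \eqref{class}.

\section{A priori Estimates}\label{sec:AP}

Here we collect four statements, whose proofs occupy Sections \ref{sec:Prop}--\ref{sec:Glue} and do not depend on Sections \ref{sec:Rep} and \ref{sec:Main}. The first concerns linear equations.

\begin{prop}\label{linear}
Let $L=\p_t-\Delta+b\cdot\n+c$ in space dimension $d\ge0$, where $b\in\cK^{-1}$, $c\in\cK^{-2}$ and $\sqrt\tau|b|+\tau|c|\to0$ as $\rho\to0$.
\begin{enumerate}
\item[(1)] $L$ maps $\cK^k$ onto $\cK^{k-2}$, for every $k\in\Z$.
\item[(2)] Let $v\in\cP^k$ and $Lv\in\cP^{k-1}$. If $|v|+\sqrt\tau|\n v|\lesssim\tau^{\gamma/2}\lra y^m$ on some $R_\delta$, for some $\gamma>k$ and some $m$, then $v\in\cP^{k+1}$.
\item[(3)] The spaces $N_k:=\{v\in\cP^k: Lv\in\cP^{k-1}\}/\cP^{k+1}$ satisfy $N_{-1}=0$, $\dim N_0\le1$ and $\dim N_1\le d$.
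\end{enumerate}
\end{prop}

\begin{cor}\label{improve}
An almost solution of order $k\ge3$ becomes one of order $k+\frac12$ after adding a suitable element of $\cA^{2,k}$.
\end{cor}

\begin{proof}
By Lemma \ref{alg}(2), it suffices to solve $L_0V=F$ with $V\in\cA^{2,k}$, for a term $F=z^\alpha\pi^\beta W\in\cA^{0,k-2}$. Proposition \ref{linear}(1) gives $V_1=z^\alpha\pi^\beta W_1\in\cA^{2,k}$ with $L_\psi V_1=F$. The error $\Delta_zV_1$ lies in $\cA^{0,k-2}$ and has lower degree in $z$, so we conclude by induction on this degree.
\end{proof}

In the next two propositions the origin is an ODE point. Let
\[
E:=\{e\in\R^n:\ \p_e\phi\in\cP^2\},\qquad l:=n-\dim E,
\]
choose orthogonal coordinates $x=(x',z)$ with $E=\{x'=0\}$, and put $\psi(\xi,t):=\phi(\xi,0,t)$. Since $\n_z\phi\in\cP^2$, we have
\begin{equation}\label{start}
\phi(x,t)-\psi(x',t)\in\cP^3,\qquad Q(\psi)=\big(\phi\Delta_z\phi-q|\n_z\phi|^2\big)\big|_{z=0}\in\cP^3 .
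\end{equation}
Together with Lemma \ref{basic}, this shows that $\psi$ is a base profile with $\cK=\cP$.

\begin{prop}\label{transversal}
$\psi(\xi,t)\sim\Gamma(\xi,\tau)$ as $(\xi,t)\to0$.
\end{prop}

\begin{prop}\label{compare}
Fix $M\ge3$, $C_0\ge1$ and an integer $N\ge3M$. Let $\Phi$ be an almost solution of order $N$ for $(f,g)$, with $\phi-\Phi^{f,g}\in\cP^N$. Then, as $r\to0$,
\[
\phi\big(g(z_0)+\xi,\,z_0,\,-\tau_0\big)\sim\Gamma\big(\xi,\tau_0+f(z_0)\big),
\]
uniformly over all $z_0,\tau_0,\xi$ with
\begin{equation}\label{hyp}
\begin{gathered}
|z_0|\le r,\qquad r^M\le\tau_0\le r^2,\qquad|\xi|\le\sqrt{\tau_0}\,|\ln r|,\\
-\tau_0/2\le f(z_0)\le C_0\tau_0,\qquad|\n f(z_0)|^2\le C_0r\tau_0 .
\end{gathered}
\end{equation}
\end{prop}

The last statement produces exact solutions.

\begin{prop}\label{glue}
Let $a_1,\dots,a_J\in\R^n$ be distinct, and let $K\ge2$ be an integer. Let $\phi_1,\dots,\phi_J$ be smooth on $\{\tau>0,\ \rho<r_0\}$, and bounded together with their derivatives up to order two away from the origin. Assume that
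\[
\phi_i\gtrsim\rho^K,\qquad|\n\phi_i|\lesssim1,\qquad|Q(\phi_i)|\lesssim\rho^{3K}\phi_i,\qquad\sqrt\tau|\n\phi_i|/\phi_i\to0\ \text{ as }\rho\to0 .
\]
Then for small $\delta$ the equation in \eqref{NLH} has a solution on $\R^n\times[-\delta,0)$, with nonnegative initial value $u_0\in C_c^\infty$, which is bounded away from the points $(a_i,0)$ and satisfies $u(a_i+x,t)\sim((p-1)\phi_i(x,t))^{-1/(p-1)}$ as $\rho\to0$. Statement (2) of Theorem \ref{main2} holds for this solution.
\end{prop}

\section{Reparametrization of Solutions}\label{sec:Rep}

Let the origin be an ODE point, with $l$ and $\psi$ as in Section \ref{sec:AP}.

\begin{prop}\label{reparam}
There are formal power series $\hat f=\sum_{j\ge3}f_j$ and $\hat g=\sum_{j\ge2}g_j$, with $f_j,g_j$ homogeneous of degree $j$ in $z$, having the following property. For each integer $k\ge3$, and for $f=\sum_{j<k}f_j$ and $g=\sum_{j<k-1}g_j$, there is an almost solution $\Phi$ of order $k-\frac12$ with $\phi-\Phi^{f,g}\in\cP^k$.
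\end{prop}

\begin{proof}
We let $L_0$ act also on functions of $(x',z,t)$. By \eqref{start}, $L_\phi-L_0$ maps $\cP^j$ into $\cP^{j-1}$, so these two operators have the same spaces $N_j$. Since $\p_t\phi\to-1$, the space $N_0$ is spanned by $\p_t\phi$.

The $n$ functions $\p_{x'_i}\phi$ and $z_j\p_t\phi$ define elements of $N_1$, because $L_0(z_j\p_t\phi)=z_jL_0\p_t\phi-2\p_t\p_{z_j}\phi\in\cP^0$. These elements are independent. Indeed, suppose that $\p_e\phi+(e'\cdot z)\p_t\phi\in\cP^2$ with $e\in E^\perp$. Differentiating in $z$ gives $e'\p_t\phi\in\cP^1$, so $e'=0$, and then $e\in E$, so $e=0$. By Proposition \ref{linear}(3) they form a basis of $N_1$.

We now argue by induction on $k$. For $k=3$ take $\Phi=\psi$, which is even of order $3$. Suppose that the statement holds for some $k$. By Corollary \ref{improve} and \eqref{eval}, we may raise the order of $\Phi$ to $k+\frac12$ while keeping $v:=\phi-\Phi^{f,g}\in\cP^k$. Then $Q(\phi-v)\in\cP^{k+1}$. Since $2k-2\ge k+1$, identity \eqref{Qexp} gives
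\begin{equation}\label{L0v}
L_0v\in\cP^{k-1}.
\end{equation}
The operator $L_0$ commutes with $\p_z$, so $\p_z^\alpha v$ defines an element of $N_{k-|\alpha|}$. For $|\alpha|=k+1$ this means that $\p_z^\alpha v\in\cP^0$. Taylor's formula in $z$ now gives
\[
v\equiv\sum_{|\alpha|\le k}z^\alpha v_\alpha(x',t)\pmod{\cP^{k+1}},\qquad v_\alpha\in\cP^{k-|\alpha|}.
\]
Restrict the bases of $N_0$ and $N_1$ to $z=0$. We find that for $|\alpha|=k$ the function $v_\alpha$ is a multiple of $\p_t\psi$ modulo $\cP^1$, and for $|\alpha|=k-1$ it is a combination of the $\p_{x_i'}\psi$ modulo $\cP^2$. Hence there are homogeneous polynomials $f_k$ and $g_{k-1}$ with
\begin{equation}\label{modes}
v+f_k\,\p_t\psi+g_{k-1}\cdot\n\psi\in\mathcal B+\cP^{k+1},\qquad
\mathcal B:=\Big\{\sum_{|\alpha|\le k-2}z^\alpha W_\alpha(x',t):\ W_\alpha\in\cP^{k-|\alpha|}\Big\}.
\end{equation}

Put $\tilde f=f+f_k$ and $\tilde g=g+g_{k-1}$. The derivative of $\Phi^{f,g}$ along the segment from $(f,g)$ to $(\tilde f,\tilde g)$ is the evaluation of $-f_k\p_t\Phi-g_{k-1}\cdot\n_\xi\Phi+\n f_k\cdot\n_\pi\Phi$. Here $\n_\pi\Phi\in\cA^{1,3/2}$ evaluates into $\cP^2$. Therefore
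\[
\Phi^{\tilde f,\tilde g}-\Phi^{f,g}\equiv-f_k\,\p_t\psi-g_{k-1}\cdot\n\psi\pmod{\cP^{k+1}}.
\]

By Lemma \ref{alg}(3) and Corollary \ref{improve}, there is $V\in\cA^{2,k}$ such that $\Phi+V$ is of order $k+\frac12$ for $(\tilde f,\tilde g)$. The terms of $V$ with $\beta\ne0$ evaluate into $\cP^{k+1}$. So do those with $\beta=0$ and $|\alpha|\ge k-1$, since they have $j\ge2$. Thus $V^{\tilde f,\tilde g}\in\mathcal B+\cP^{k+1}$, and by \eqref{modes}
\[
\tilde v:=\phi-(\Phi+V)^{\tilde f,\tilde g}\equiv V'\pmod{\cP^{k+1}}\qquad\text{for some }V'\in\mathcal B .
\]
The argument leading to \eqref{L0v} applies to $\tilde v$, so $L_0V'\in\cP^{k-1}$. Regard $V'$ as an element of $\cA^{2,k}$. The coefficient of $z^\alpha$ in $L_0V'$ lies in $\cP^{k-1-|\alpha|}$ and vanishes for $|\alpha|>k-2$, so $L_0V'\in\cA^{0,k-1}$. By Lemma \ref{alg}(2), $\tilde\Phi:=\Phi+V+V'$ is still of order $k+\frac12$, and $\phi-\tilde\Phi^{\tilde f,\tilde g}\in\cP^{k+1}$. This completes the induction.
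\end{proof}

\section{Proof of Main Theorems \ref{main1} and \ref{main2}}\label{sec:Main}

We need two elementary facts. First,
\begin{equation}\label{slow}
\theta'\sim\theta\ \text{ and }\ \xi'-\xi=o(\sqrt\theta)\quad\Longrightarrow\quad\Gamma(\xi',\theta')\sim\Gamma(\xi,\theta).
\end{equation}
Second, let $f=O(|z|^3)$ be a polynomial and put $\omega(r):=\max_{|z|\le r}(-f)\ge0$. Then we have the Glaeser-type inequality
\begin{equation}\label{glaeser}
|\n f(z)|^2\lesssim r\big(f(z)+\omega(2r)\big)\qquad\text{for }|z|\le r\le1 .
\end{equation}
Indeed, $-\omega(2r)\le f(z)+\n f(z)\cdot h+Cr|h|^2$ for $|h|\le r$, and for large $C$ we may take $h=-\n f(z)/(2Cr)$.

\begin{proof}[Proof of Theorem \ref{main1}]
\emph{The sign of $f$.} Fix $M\ge3$, and take $f,g,\Phi$ from Proposition \ref{reparam} with $k$ large. We claim that $\omega(r)=O(r^M)$. The function $\omega$ is semialgebraic, so otherwise $\omega(r)\sim cr^\sigma$ with $c>0$ and $3\le\sigma<M$. Let $z_0$ be a point where the maximum defining $\omega(r)$ is attained, and take $\tau_0=2\omega(r)$ and $\xi=0$. By \eqref{glaeser}, conditions \eqref{hyp} hold for small $r$ with a fixed $C_0$. Proposition \ref{compare} gives $\phi(g(z_0),z_0,-\tau_0)\sim\tau_0/2$. This contradicts the bound $\phi\ge(1-o(1))\tau$, and proves the claim.

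By Borel's lemma there are smooth functions with Taylor series $\hat f$ and $\hat g$. From now on $f$ and $g$ denote these functions. By the claim, the negative part $f_-$ vanishes to infinite order at $0$. Take a dyadic partition of unity $\{\chi_j\}$ near $z=0$, and add to $f$ the function $\sum_j\chi_j\sup_{\operatorname{supp}\chi_j}f_-$, which is smooth and vanishes to infinite order. Then $f\ge0$, and consequently $f=O(|z|^4)$.

\emph{The asymptotics.} Fix $M\ge3$. For $(x,t)$ near the origin put
\[
r=\rho,\qquad\xi=x'-g(z),\qquad\tau_0=\max\big\{\tau,\ f(z),\ r^M,\ 4|\xi|^2/|\ln r|^2\big\}\le r^2 .
\]
For large $k$, the polynomials of Proposition \ref{reparam} differ from $f$ and $g$ by $O(r^{M+1})$ on the ball of radius $2r$. By \eqref{glaeser} they satisfy \eqref{hyp} at $z_0=z$. Proposition \ref{compare} and \eqref{slow} give $\phi(x,-\tau_0)\sim\Gamma(\xi,\tau_0+f(z))$. Since $\p_t\phi\to-1$, we obtain
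\begin{equation}\label{last}
\phi(x,t)=(1+o(1))\,\Gamma(\xi,\tau_0+f(z))-(\tau_0-\tau).
\end{equation}

Let $\ell^2=\tau+f(z)+|\xi|^2$. If $\ell^2<r^M$, then both $\phi$ and $\Gamma_{f,g}$ are $O(r^M)$. If $\ell^2\ge r^M$, then $\tau_0\le\ell^2$ and $|\ln\ell|\asymp|\ln r|$. In this case
\[
\Gamma(\xi,\tau_0+f(z))=\tau_0-\tau+(1+o(1))\Gamma_{f,g},\qquad\tau_0\lesssim\Gamma_{f,g}+r^M .
\]
In both cases \eqref{last} yields $\phi=(1+o(1))\Gamma_{f,g}+O(r^M)$. Finally, $r^M=o(\Gamma_{f,g}+|x|^{M-1})$, and $M$ is arbitrary.
\end{proof}

For the converse we need a base profile on a full neighbourhood. The Appendix derives the following from (B).

\begin{lemma}\label{baseS}
For each $l\ge0$ there is a base profile $\psi$ on $\R^l$, with $\cK=\cS$, such that $\psi\sim\Gamma(\xi,\tau)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main2}]
Consider one of the data, with $f\gtrsim|z|^{K_0}$ for an integer $K_0\ge4$. By \eqref{slow} we may replace $f$ and $g$ by their Taylor polynomials of degree $K_0$. Put $K=K_0+1$. Starting from the base profile of Lemma \ref{baseS} and applying Corollary \ref{improve} repeatedly, we find an almost solution $\Phi$ of order $3K+3$. Let $\tilde\phi=\Phi^{f,g}$.

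We have $\rho^{K_0}\lesssim\ell^2\lesssim\rho^2$, and $|\n f|^2\lesssim\rho f$ by \eqref{glaeser}. So \eqref{regime} holds with $r=\rho$ in a full neighbourhood of the origin. Moreover $\psi^{f,g}\sim\Gamma_{f,g}\gtrsim\ell^2/|\ln\rho|$. Hence \eqref{size} and Lemma \ref{alg}(1) give
\[
\tilde\phi\sim\Gamma_{f,g},\qquad|\n\tilde\phi|\le|(\n\psi)^{f,g}|+O(\rho^{1/4}\ell),\qquad|Q(\tilde\phi)|\lesssim\rho^{3K}\tilde\phi .
\]
Since $\tau\le\tau+f\le\ell^2$, the second estimate and \eqref{base} show that $\sqrt\tau|\n\tilde\phi|/\tilde\phi\to0$. Thus $\tilde\phi$ satisfies the hypotheses of Proposition \ref{glue}. We make this construction for each datum, with a common $K_0$, apply that proposition, and shift time by $\delta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{iff}]
By \eqref{asym}, the bound on $u$ implies $\Gamma_{f,g}\gtrsim|x|^{K(p-1)}$. So the term $|x|^M$ can be dropped from \eqref{asym}. Taking $x'=g(z)$ and $t\to t^*$ shows that the datum is of finite type. The converse is Theorem \ref{main2}.
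\end{proof}

\section{Estimate of the Propagators (Proposition \ref{linear})}\label{sec:Prop}

In the variables $(y,s)$ we have
\[
\tau L=\p_s-\cL-A,\qquad\cL:=\Delta_y-\tfrac12y\cdot\n_y,\qquad A:=-\sqrt\tau\,b\cdot\n_y-\tau c .
\]
Let $\Pi_j$ be the orthogonal projection in $L^2(e^{-|y|^2/4}dy)$ onto the Hermite polynomials of degree $j$, on which $\cL=-j/2$. We set $\Pi_j=0$ for $j<0$, $\Pi_{<k}=\sum_{j<k}\Pi_j$ and $\Pi_{\ge k}=1-\Pi_{<k}$. For $m\in\R$ put
\[
\|V\|_m=\|\lra y^{-m}V\|_\infty,\qquad\|V\|'_m=\|V\|_m+\|\n_yV\|_m .
\]

\begin{lemma}\label{semigroup}
Let $k\in\Z$, $m\ge k-1$ and $r>0$. Then
\[
\|e^{r\cL}\Pi_{\ge k}V\|'_m\lesssim e^{-\min(k,m)r/2}\min\big\{\|V\|_m',\ (1+r^{-1/2})\|V\|_m\big\}.
\]
\end{lemma}

\begin{proof}
The projection $\Pi_{\ge k}$ is bounded in both norms. By Mehler's formula, $e^{r\cL}V(y)=W(Y)$, where $Y=e^{-r/2}y$ and $W=e^{(1-e^{-r})\Delta}V$. This gives the claim for $r\le1$.

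Let $r\ge1$ and $\|V\|_m=1$. Then each derivative of $W$ is $O(\lra Y^m)$. For $k\le0$ it remains to note that $e^{-r/2}\lra y\le\lra Y\le\lra y$. For $k\ge1$, let $\tilde W$ be $W$ minus its Taylor polynomial of degree $k-1$ at $0$, and put $\sigma=e^{-r/2}\lra y$. The quantity $|\tilde W(Y)|+e^{-r/2}|\n\tilde W(Y)|$ is $O(\sigma^k)$ for $|Y|\le1$, in which case $\sigma\le2$, and it is $O(\sigma^m)$ for $|Y|\ge1$. In both cases it is $O(e^{-\min(k,m)r/2}\lra y^m)$. Finally, $\Pi_{\ge k}$ commutes with $e^{r\cL}$ and annihilates the Taylor polynomial.
\end{proof}

Let $X_{\gamma,m}$ and $Y_{\gamma,m}$ be the spaces of functions on $\R^d\times[s_0,\infty)$ with the norms $\sup_se^{\gamma s/2}\|V(s)\|'_m$ and $\sup_se^{\gamma s/2}\|V(s)\|_m$, respectively. If $k-1<\gamma<\min(k,m)$, Lemma \ref{semigroup} shows that
\begin{equation}\label{G}
G_kH(s):=\int_{s_0}^se^{(s-\sigma)\cL}\Pi_{\ge k}H(\sigma)\,d\sigma-\int_s^\infty e^{(s-\sigma)\cL}\Pi_{<k}H(\sigma)\,d\sigma
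\end{equation}
is a right inverse of $\p_s-\cL$, bounded from $Y_{\gamma,m}$ to $X_{\gamma,m}$ uniformly in $s_0$.

In the next two lemmas the coefficients of $A$ are measurable and bounded on $\R^d\times[s_0,\infty)$ by a constant $\eta$, which is small in terms of $d$ and the exponents involved. Solutions are understood in the Duhamel sense.

\begin{lemma}\label{gap}
Let $k-1<\gamma\le\gamma'<\min(k,m)$ and $H\in Y_{\gamma',m}$. Then the equation $(\p_s-\cL-A)V=H$ has a solution in $X_{\gamma',m}$, and every solution in $X_{\gamma,m}$ belongs to $X_{\gamma',m}$.
\end{lemma}

\begin{proof}
For $\|V_0\|_m'<\infty$, the map $V\mapsto e^{(s-s_0)\cL}\Pi_{\ge k}V_0+G_k(AV+H)$ is a contraction in both spaces. A solution in $X_{\gamma,m}$ is a fixed point of this map with $V_0=V(s_0)$, because $e^{js/2}\Pi_jV(s)\to0$ for $j<k$.
\end{proof}

\begin{lemma}\label{dominant}
Let $\nu=\frac1{10}$, $k\in\Z$ and $m\ge k+\frac14$. Let $\mathcal V$ be a finite dimensional space of functions, with some norm $|\cdot|$, such that each $V\in\mathcal V$ satisfies
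\[
\|V(s)\|'_m=O(e^{\nu s}),\qquad\|H(s)\|_m=O(e^{-\nu s}),\quad\text{where }H:=(\p_s-\cL-\tfrac k2-A)V .
\]
Then, with $C$ depending only on $d,k,m$,
\begin{equation}\label{dom}
\sup_{\sigma\ge s_0}e^{-\nu|s-\sigma|}\|V(\sigma)\|'_m\le C\|\Pi_kV(s)\|_m+C_{\mathcal V}|V|e^{-\nu s}.
\end{equation}
If no nonzero $V\in\mathcal V$ satisfies $\|V(s)\|_m'=O(e^{-\nu s/4})$, then for all large $s$ and all $V\in\mathcal V$,
\begin{equation}\label{lower}
\|\Pi_kV(s)\|_m\ge e^{-\nu s/4}|V|.
\end{equation}
In particular, in that case $\dim\mathcal V\le\operatorname{rank}\Pi_k$.
\end{lemma}

\begin{proof}
Put $\tilde H=AV+H$ and $\cL_k=\cL+k/2$. Then $\Pi_kV(\sigma)=\Pi_kV(s)+\int_s^\sigma\Pi_k\tilde H$, and
\begin{equation}\label{duh}
\begin{split}
(1-\Pi_k)V(\sigma)={}&e^{(\sigma-s_0)\cL_k}\Pi_{\ge k+1}V(s_0)+\int_{s_0}^\sigma e^{(\sigma-\sigma')\cL_k}\Pi_{\ge k+1}\tilde H\,d\sigma'\\
&-\int_\sigma^\infty e^{(\sigma-\sigma')\cL_k}\Pi_{<k}\tilde H\,d\sigma' .
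\end{split}
\end{equation}
The kernels in \eqref{duh} decay at a rate of at least $\frac18>\nu$. So all three integral operators are bounded for the weight $e^{-\nu|s-\sigma|}$, uniformly in $s$. The left side of \eqref{dom} is finite, and for small $\eta$ it absorbs the contribution of $AV$. This proves \eqref{dom}.

It follows that $\|\p_s\Pi_kV\|_m\le C\eta\|\Pi_kV\|_m+C_{\mathcal V}|V|e^{-\nu s}$, and we may assume $C\eta\le\nu/4$. Suppose that \eqref{lower} fails for unit vectors $V_j$ at times $s_j\to\infty$. Gronwall's inequality, applied backwards from $s_j$, gives $\|\Pi_kV_j(s)\|_m\lesssim e^{-\nu s/4}$ for $s\le s_j$, uniformly in $j$. By \eqref{dom}, a limit point $V$ of the $V_j$ satisfies $\|V(s)\|'_m=O(e^{-\nu s/4})$, which was excluded.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
Fix a small $\delta$, and extend $b$ and $c$ by zero outside $R_\delta$ if $\cK=\cP$, or outside $\{\rho<\delta\}$ if $\cK=\cS$. In both cases $\sup_x(\sqrt\tau|b|+\tau|c|)\to0$ as $\tau\to0$. So Lemmas \ref{gap} and \ref{dominant} apply, for any exponents, once $s_0$ is large.

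(1) Let $F\in\cK^{k-2}$, extended by zero in the same way, and let $\gamma<k$. If $\cK=\cS$, then $\tau F\in Y_{\gamma,k}$. If $\cK=\cP$, then $\tau F\in Y_{\gamma,m}$ for all large $m$, depending on $\gamma$. Indeed, on a smaller region $R_{\delta'}$ this follows from \eqref{class}, and outside it $\lra y^m\ge\tau^{-m\delta'}$ beats any fixed power of $\tau$.

We solve $Lv=F$ by Lemma \ref{gap} with $\gamma=k-\frac12$. We then use the second part of that lemma, increasing $s_0$, and also $m$ if $\cK=\cP$. For every $\eps>0$, the same function $v$ obeys
\[
|v|\lesssim\tau^{(k-\eps)/2}\lra y^{m(\eps)}\quad(\cK=\cP),\qquad\quad|v|\lesssim\tau^{-\eps/2}\rho^k\quad(\cK=\cS).
\]
Consider a backward parabolic cylinder of radius $\rho^{1+\eps}$ with vertex $(x,t)$, where for $\cK=\cP$ the vertex lies in a sufficiently small $R_{\delta'}$. The $L^2$ average of $v$ over this cylinder is $O(\rho^{k-2\eps})$. After rescaling the cylinder to unit size, the coefficients of $L$ are bounded together with any given number of derivatives. Interior estimates now give $v\in\cK^k$.

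(2) Let $\chi\in C_c^\infty(B_1)$ be equal to $1$ near $0$, and put $\tilde v=\chi(\tau^\delta y)v$. The commutator of $L$ with this cutoff produces terms bounded by a power of $\tau$ and supported in $|y|\gtrsim\tau^{-\delta}$. Hence for each $\gamma'<k+1$ we have $\tau L\tilde v\in Y_{\gamma',m}$ for large $m$. By hypothesis $\tilde v\in X_{\gamma,m}$, where we may assume $k<\gamma<k+1$. Lemma \ref{gap} gives $\tilde v\in X_{\gamma',m}$, and interior estimates give $v\in\cP^{k+1}$ as above.

(3) Take finitely many functions $v_i$ which are independent in $N_k$, and let $\mathcal V$ be spanned by the functions $e^{ks/2}\tilde v_i$. For large $m$ it satisfies the hypotheses of Lemma \ref{dominant}, and by (2) none of its nonzero elements decays exponentially. So $\dim N_k\le\operatorname{rank}\Pi_k$.
\end{proof}

\section{Effective Equations (Proposition \ref{transversal})}\label{sec:LS}

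For $l=0$ the proposition is contained in Lemma \ref{basic}, so let $l\ge1$. Let $\chi(x)$ be a cutoff function equal to $1$ near $0$. Take $L=L_\phi$, with the lower order coefficients set to zero outside $\operatorname{supp}\chi$. If this support is small and $s_0$ is large, then $\eta$ is as small as we wish. Put
\[
v=\n_x(\chi\phi),\qquad V=e^{s/2}v,\qquad V_e=e\cdot V\quad(e\in\R^n).
\]
By Lemma \ref{basic}, $\tau Lv$ is bounded, and it vanishes near $x=0$. Hence $\|\tau Lv\|_m\lesssim e^{-ms/2}$ for $m\ge0$. Also $|v|+|\n_yv|\lesssim\rho^2/\sqrt\tau$, and $\rho\le1$ on the support of $v$, so $v\in X_{1/4,5/4}$. Lemma \ref{gap} improves this to $v\in X_{4/5,5/4}$. Thus the functions $V_e$ satisfy the hypotheses of Lemma \ref{dominant} with $k=1$ and $m=5/4$.

Write $\Pi_1V=B(s)y$ and $\beta(s)=\|B(s)\|$. The matrix $B$ is the Gaussian mean of the Hessian of $\chi\phi$, so it is symmetric. Since $V\to0$ locally uniformly and $|V|\lesssim\lra y^2$, we have $\beta\to0$. For $e\in E$ we have $Be=O(e^{-s/3})$, by the definition of $E$. For nonzero $e\in E^\perp$, Proposition \ref{linear}(2) shows that $V_e$ does not decay exponentially. So \eqref{lower} gives $|Be|\gtrsim e^{-s/40}$ for unit vectors $e\in E^\perp$. For such $e$ and large $s$, estimate \eqref{dom} becomes
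\[
\|V_e(\sigma)\|'_{5/4}\lesssim e^{\nu|s-\sigma|}|B(s)e|,\qquad\|V(\sigma)\|'_{5/4}\lesssim e^{\nu|s-\sigma|}\beta(s).
\]

In the region where $\chi=1$ we have
\begin{equation}\label{Aform}
A=-2q\frac\tau\phi\,V\cdot\n_y+q\frac{\tau^2}{\phi^2}|V|^2,
\end{equation}
so the coefficients of $A$, being bounded, are $O(|V|)$. Elsewhere they are $O(e^{-5s/8}\lra y^{5/4})$. Therefore $\|AV_e(\sigma)\|_{5/2}\lesssim e^{2\nu|s-\sigma|}\beta(s)|B(s)e|$, and the same holds for $V$ with $\beta(s)^2$ on the right. We insert these bounds into \eqref{duh} with $m=5/2$, for which the kernels decay at the rate $\frac12>2\nu$. The result is
\begin{equation}\label{second}
\|V_e-Be\cdot y\|'_{5/2}\lesssim\beta|Be|,\qquad\|V-By\|'_{5/2}\lesssim\beta^2 .
\end{equation}
The factor $\tau/\phi$ is bounded and tends to $1$ locally uniformly in $y$. Applying $\Pi_1$ to the equation for $V_e$ and using \eqref{Aform} and \eqref{second}, we arrive at the effective equation
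\begin{equation}\label{riccati}
\p_sB\,e=-2qB^2e+o(\beta|Be|),\qquad\text{uniformly in unit vectors }e\in E^\perp .
\end{equation}

The compression of $B$ to $E^\perp$ differs from $B$ by $O(e^{-s/3})=o(\beta|Be|)$, so it also satisfies \eqref{riccati}. Its eigenvalues $\lambda_1\le\dots\le\lambda_l$ are locally Lipschitz and do not vanish for large $s$, and $\beta\sim\max_i|\lambda_i|$. Taking for $e$ an eigenvector, we get for almost every $s$
\[
\p_s\ln|\lambda_i|=-2q\lambda_i+o(\beta).
\]
Since $\lambda_i\to0$, this forces $\int^\infty\beta\,ds=\infty$.

Suppose that $\lambda_1<0$. If $\lambda_l>0$, then $\p_s\ln(|\lambda_1|/\lambda_l)\ge q\beta$ for large $s$. So, whatever the sign of $\lambda_l$, we have $|\lambda_1|\sim\beta$. But then $|\lambda_1|$ is eventually increasing, which is impossible. Hence $\lambda_1>0$. The ratio $\varrho=\lambda_1/\lambda_l$ obeys $\p_s\ln\varrho=2q\beta(1-\varrho+o(1))$, so $\varrho\to1$. Finally, $\p_s\lambda_l^{-1}=2q+o(1)$. Thus $\lambda_i\sim1/(2qs)$ for all $i$.

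Integrating the second estimate in \eqref{second} along a ray in $E^\perp$, we find for $y=\xi/\sqrt\tau$ with $|y|\le s^{3/5}$ that
\[
\psi(\xi,t)=\tau\Big[1+o(1)+(1+o(1))\frac{|y|^2}{4qs}+O\big(s^{-2}\lra y^{7/2}\big)\Big]\sim\Gamma(\xi,\tau).
\]
If $|y|>s^{3/5}$, define $\tau_1>\tau$ by $|\xi|^2=\tau_1|\ln\tau_1|^{6/5}$. Then $\psi(\xi,t)=\psi(\xi,-\tau_1)+O(\tau_1)$ by Lemma \ref{basic}, and $\tau_1=o(|\xi|^2/|\ln|\xi||)$. So $\psi(\xi,t)\sim\Gamma(\xi,\tau_1)\sim\Gamma(\xi,\tau)$. \qed

\section{Estimate of the Fluctuation (Proposition \ref{compare})}\label{sec:Comp}

Put $x_0=(g(z_0),z_0)$, $\Lambda=|\ln r|^2$ and
\[
\Omega=\{\tau_0\le\tau\le r^2,\ |x-x_0|\le\Lambda\sqrt\tau\}.
\]
In $\Omega$ we have $|x|+|\n^2f|\lesssim\Lambda r$. By \eqref{hyp} it follows that
\[
|\n f(z)|\lesssim\sqrt{r\tau},\qquad f(z)-f(z_0)=o(\tau),\qquad\tau+f(z)\asymp\tau,\qquad|x'-g(z)|\lesssim\Lambda\sqrt\tau .
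\]
So \eqref{regime} holds with $\Lambda r$ in place of $r$. Moreover, once $r$ is small, the point $(x'-g(z),t-f(z))$ lies in any given $R_\delta$. By \eqref{size}, the function $\tilde\phi=\Phi^{f,g}$ satisfies in $\Omega$
\[
\tilde\phi=\psi^{f,g}+o(\tau),\qquad|\n\tilde\phi|\le|(\n\psi)^{f,g}|+o(\sqrt\tau),\qquad|Q(\tilde\phi)|\le r^{N-3}\tilde\phi .
\]
Hence both $k_1:=\n\phi/\phi$ and $k_2:=\n\tilde\phi/\tilde\phi$ are $o(\tau^{-1/2})$. The fluctuation $v=\phi-\tilde\phi$ satisfies the exact linear equation
\[
\p_tv-\Delta v+q(k_1+k_2)\cdot\n v-q(k_1\cdot k_2)\,v=-Q(\tilde\phi)/\tilde\phi .
\]
In the variables $y=(x-x_0)/\sqrt\tau$ and $s$, this gives
\[
|\p_sv-\cL v|\le|\n_yv|+|v|+r^{N-1}.
\]

Since $v\in\cP^N$, we have $|v|\le r^{N-1}$ at $\tau=r^2$. Also $|v|\le1$ on $|y|=\Lambda$. Because $\cL e^{\lra y}\le(n+1)e^{\lra y}$, the function
\[
h=r^{N-1}\Big(\frac{r^2}\tau\Big)^2+\Big(\frac{r^2}\tau\Big)^{n+3}e^{\lra y-\Lambda}
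\]
satisfies $\p_sh-\cL h\ge|\n_yh|+h+r^{N-1}$. The maximum principle gives $|v|\le h$ in $\Omega$. At $\tau=\tau_0$ and for $|y|\le|\ln r|$, we conclude that
\[
|v|\le r^{N+3-2M}+r^{-M(n+3)}e^{-\Lambda/2}=o(\tau_0).
\]
Thus $\phi\sim\psi^{f,g}$ at these points, and Proposition \ref{transversal} finishes the proof. \qed

\section{From Almost Solutions to Solutions (Proposition \ref{glue})}\label{sec:Glue}

We work on $\R^n\times[-\delta,0)$, and all constants are independent of $\delta$. Let
\[
\bar\rho=\min_i\rho(x-a_i,t),\qquad\rho_*=\min(\bar\rho,1),\qquad m=3K.
\]
Put $U_i=((p-1)\phi_i(x-a_i,t))^{-1/(p-1)}$. Choose cutoffs $0\le\chi_i(x)\le1$, equal to $1$ near $a_i$, with small disjoint supports. We look for a solution in the form
\[
u=U+Zv,\qquad U=\sum\chi_iU_i,\qquad Z=1+\sum\chi_i(U_i^p-1).
\]
The equation for $v$ is
\begin{equation}\label{veq}
\p_tv-\Delta v=F-b\cdot\n v-cv+\mathcal N(v),
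\end{equation}
where
\begin{gather*}
F=-\frac{\p_tU-\Delta U-U^p}Z,\qquad b=-\frac{2\n Z}Z,\qquad c=\frac{\p_tZ-\Delta Z}Z-pU^{p-1},\\
\mathcal N(v)=\frac{|U+Zv|^{p-1}(U+Zv)-U^p-pU^{p-1}Zv}Z .
\end{gather*}
By \eqref{Q}, near $a_i$ we have
\[
F=\frac{Q(\phi_i)}{\phi_i},\qquad b=2q\frac{\n\phi_i}{\phi_i},\qquad c=-q\frac F{\phi_i}-q\frac{|\n\phi_i|^2}{\phi_i^2}.
\]
Elsewhere these functions are bounded. Therefore
\begin{equation}\label{coef}
|F|\lesssim\rho_*^m,\qquad|b|^2+|c|\lesssim\rho_*^{-2K},\qquad\sup\big(\sqrt\tau|b|+\tau|c|\big)\to0\ \text{ as }\delta\to0 .
\end{equation}
For $|v|\le\rho_*^{2K}$ the derivative $\p_v\mathcal N$ is bounded, since near $a_i$ it is $O(U^{2p-2}|v|)$. Let $\mathcal N_*(v)$ be $\mathcal N$ evaluated at the point of $[-\rho_*^{2K},\rho_*^{2K}]$ closest to $v$. It is uniformly Lipschitz in $v$, and $\mathcal N_*(0)=0$. We first solve \eqref{veq} with $\mathcal N_*$ in place of $\mathcal N$.

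\emph{A right inverse of the heat operator.} Consider the operator $G_m$ of \eqref{G} on $Y_{m-1/2,m}$, with $s_0=-\ln\delta$. Fix a linear map $I:\operatorname{Ran}\Pi_{<m}\to C_c^\infty(B_1)$ with $\Pi_{<m}I=1$. Adding $e^{(s-s_0)\cL}\Pi_{\ge m}I(G_mH(s_0))$ to $G_mH$ preserves the equation and the bound, and changes the initial value to $I(G_mH(s_0))$. Passing to the original variables, centred at $a_i$, we obtain a right inverse $G^{(i)}$ of $\p_t-\Delta$.

Take a smooth partition of unity $\{\vartheta_i\}$ on $\R^n$ with $\vartheta_i=1$ near $a_i$. Take smooth functions $\zeta_i$, constant near infinity, which are equal to $1$ on $\operatorname{supp}\vartheta_i$ and to $0$ near $a_j$ for $j\ne i$. Then $\rho(x-a_i,t)\asymp\bar\rho$ on $\operatorname{supp}\zeta_i$. So the operator $Gw=\sum\zeta_iG^{(i)}(\vartheta_iw)$ satisfies
\begin{equation}\label{Gbound}
|Gw|+\sqrt\tau|\n Gw|\lesssim\tau^{-1/4}\bar\rho^{\,m}\|w\|,\qquad\|w\|:=\sup\tau^{5/4}\bar\rho^{-m}|w| .
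\end{equation}
The commutators with the $\zeta_i$ give $\|(\p_t-\Delta)Gw-w\|\lesssim\sqrt\delta\,\|w\|$. After composing $G$ with a Neumann series, we may assume that it is an exact right inverse. The initial values of $Gw$ lie in a finite dimensional space $\mathcal F_0$ of smooth functions supported in $\bigcup_iB_{\sqrt\delta}(a_i)$.

By \eqref{coef} and \eqref{Gbound}, the map $v\mapsto G(F-b\cdot\n v-cv+\mathcal N_*(v))$ is a contraction for small $\delta$. Since $\|F\|\lesssim\delta^{5/4}$, its fixed point satisfies
\begin{equation}\label{first}
|v|\lesssim\delta^{5/4}\tau^{-1/4}\bar\rho^{\,m}.
\end{equation}

\emph{Removing the truncation.} We regard $\mathcal N_*(v)$ as $v$ times a bounded potential. Let $x$ be within distance $1$ of $\{a_1,\dots,a_J\}$, and put $r=\frac14\min(\rho_*^K,\sqrt\delta)$, evaluated at $(x,t)$. We claim that
\begin{equation}\label{final}
|v(x,t)|\lesssim\delta^{5/4}r^{-1/2}\rho_*^m+\delta\rho_*^m\lesssim\delta\rho_*^{2K}.
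\end{equation}
For $\tau\ge r^2$ this follows from \eqref{first}. For $\tau<r^2$, the backward cylinder of radius $r$ with vertex $(x,t)$ lies in $\{t>-\delta\}$. In this cylinder $\rho_*$ is comparable to its value at the vertex, $r|b|+r^2|c|\lesssim1$, and the $L^2$ average of $\tau^{-1/4}$ is $O(r^{-1/2})$. So the local $L^2$--$L^\infty$ estimate for parabolic equations gives \eqref{final}.

On the rest of $\R^n$ the coefficients and $F$ are bounded, $v$ vanishes initially and grows at most polynomially, and $|v|\lesssim\delta$ on the lateral boundary. The maximum principle gives $|v|\lesssim\delta$ there.

Thus for small $\delta$ we have $|v|\le\rho_*^{2K}$ everywhere, and $v$ solves \eqref{veq}. Near $a_i$ we have $u=U_i(1+U_i^{p-1}v)=U_i(1+O(\rho_*^K))$, and elsewhere $u$ is bounded. For the same reason, the initial value $u_0=(U+Zv)|_{t=-\delta}\in C_c^\infty$ is nonnegative.

\emph{Perturbations.} Put $\mathcal F=Z(\cdot,-\delta)\mathcal F_0$. Given $h$, replace $U$ by $U+\chi_0(t)h(x)$, where $\chi_0$ is smooth, $\chi_0(-\delta)=1$ and $\chi_0=0$ for $t\ge-\delta/2$. Keep $Z$ unchanged, and read the powers $U^p$ and $U^{p-1}$ in \eqref{veq} as $|U|^{p-1}U$ and $|U|^{p-1}$. On the support of $\chi_0$ we have $\rho_*\ge\sqrt{\delta/2}$. So if $\|h\|_{C^2}$ is small in terms of $\delta$, then \eqref{coef} and the bound on $\p_v\mathcal N$ persist. The same proof gives a solution with the same asymptotics and with initial value in $u_0+h+\mathcal F$. \qed

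\section*{Appendix: Proofs of Lemmas \ref{basic} and \ref{baseS}}

\paragraph{Proof of Lemma \ref{basic}.}
By \eqref{ODE}, $\phi\to0$ and $\p_t\phi=-1-u^{-p}\Delta u\to-1$. Integrating from $t$ to $0$ gives $\phi\ge(1-o(1))\tau$ and $\phi(0,t)\sim\tau$. In particular $u^{p-1}\lesssim1/\tau$, so for every $\eps>0$ we have $|\Delta u|\le\eps^2u/\tau$ near the origin. The elliptic Harnack inequality and gradient estimate, on balls of radius $\sqrt\tau/\eps$, give $|\n u|\lesssim\eps u/\sqrt\tau$. Thus $\sqrt\tau|\n\phi|/\phi\to0$.

It follows that $\phi\sim\tau$ for bounded $y$, and hence $\phi(x,t)\le\phi(x,-\rho^2)\lesssim\rho^2$. Finally, consider the backward cylinder of radius $\sqrt\tau$ with vertex $(x,t)$, rescaled to unit size. There the function $\tilde u=u/u(x,t)$ is comparable to $1$ and solves $\p_t\tilde u=\Delta\tilde u+\lambda\tilde u^p$ with $\lambda\lesssim1$. Interior estimates give the bounds on the derivatives. \qed

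\paragraph{Proof of Lemma \ref{baseS}.}
For $l=0$ take $\psi=\tau$. For $l\ge1$ let $u$ be the solution on $\R^l$ given by (B). Consider any sequence $(x_j,-\tau_j)\to0$ and a large constant $C_1$. Let $\sigma_j\ge\tau_j$ be the smallest number with $|x_j|^2\le C_1\sigma_j|\ln\sigma_j|$, and put
\[
u_j(x,t)=\sigma_j^{\frac1{p-1}}u(x_j+\sqrt{\sigma_j}\,x,\ \sigma_jt).
\]
Along a subsequence, $|x_j|^2/(\sigma_j|\ln\sigma_j|)\to C_2\le C_1$. By \eqref{stable},
\begin{equation}\label{limit}
u_j\to\kappa\big(\tau+C_2/(4q)\big)^{-\frac1{p-1}}
\end{equation}
locally uniformly for $t<0$, and therefore with all derivatives. We claim that this convergence holds uniformly near the points $(0,-\tau_j/\sigma_j)$. This is clear if $\sigma_j=\tau_j$.

Otherwise $C_2=C_1$, and \eqref{stable} gives $|u_j|^{p-1}\le\eps/\tau$ on $B_1\times[-1,0)$, where $\eps$ is small if $C_1$ is large. We then argue as in \cite{GK}. The function $\tau^\eps|u_j|$ is a subsolution of the heat equation whose boundary values are bounded by a power of $1/\tau$. By the Gaussian decay of the heat kernel, it is bounded on $B_{3/4}$. So $|u_j|^{p-1}\lesssim\tau^{-\eps(p-1)}$ there, which is integrable in time. Repeating the argument bounds $u_j$ on $B_{1/2}\times[-1,0)$, uniformly in $j$. Parabolic regularity now extends \eqref{limit} up to $t=0$, which proves the claim.

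Since the sequence was arbitrary, $u>0$ near the origin, and $\psi=u^{1-p}/(p-1)$ satisfies
\[
Q(\psi)=0,\qquad\psi\sim\Gamma,\qquad|\n\psi|^2=o(\psi),\qquad|\p^\mu\psi|\lesssim\psi^{1-|\mu|/2}.
\]
As $\tau+\rho^2/|\ln\rho|\lesssim\Gamma\lesssim\rho^2$, these relations imply \eqref{base} with $\cK=\cS$. \qed

\end{document}
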